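\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thmIntro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\Meet}{\mathrm{Meet}}
\newcommand{\Catch}{\mathrm{Catch}}
\newcommand{\leads}{\rightsquigarrow}

\title{Circle bundles as minimal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected manifold of dimension at least five with a free circle action carries a smooth flow all of whose orbits are dense. In particular, the sphere $S^n$ carries a smooth minimal flow for every odd $n\geq 5$.
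\end{abstract}

\maketitle

\section{Introduction}

A flow on a closed manifold is \emph{minimal} if all its orbits are dense. Irrational linear flows on tori and horocycle flows of closed hyperbolic surfaces are the classical examples. It is an old problem of topological dynamics to decide which manifolds carry such a flow. The Euler characteristic must vanish, and in dimension at least three we know of no other obstruction.

The best known test case is that of the spheres. Gottschalk \cite{Gottschalk} asked in 1958 whether $S^3$ carries a minimal flow, and the question was taken up by Smale \cite{Smale}. It makes equal sense for all spheres of odd dimension. To our knowledge, it has not been answered for any of them except the circle, even for flows that are merely continuous.

Much more is known about the weaker problem of removing closed orbits. Wilson \cite{Wilson} solved it in dimension at least four by inserting \emph{plugs}, which are local modifications that trap prescribed orbits. In dimension three it was solved by Schweitzer \cite{Schweitzer} in class $C^1$ and by K.~Kuperberg \cite{KKuperberg} in class $C^\infty$; see \cite{GKuperberg,GG} for conservative versions. These flows are never minimal, because each plug contains a compact invariant set. In the opposite direction, Fish and Hofer \cite{FishHofer} proved that the Hamiltonian flow on a compact regular energy level in $\R^4$ is never minimal.

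The closest positive results are due to Fathi and Herman \cite{FH}. Using the method of Anosov and Katok \cite{AK}, they showed that a closed connected manifold with a locally free circle action has a minimal \emph{diffeomorphism}, and that one with a free action of the $2$-torus has a minimal \emph{flow}. Their flows are perturbations of periodic flows. This cannot work on spheres: if the orbit space of a free circle action has nonzero Euler characteristic, then all vector fields close to its generator have closed orbits \cite{Seifert,Fuller}.

Our main result is that one circle is nevertheless enough.

\begin{thmIntro}\label{thm:main}
Let $M$ be a closed connected manifold of dimension at least $5$ with a smooth free circle action. Then $M$ carries a $C^\infty$ vector field all of whose orbits are dense. In particular, this holds for the sphere $S^n$ for every odd $n\geq5$.
\end{thmIntro}

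The proof has a dynamical part and a topological part. In the dynamical part we apply approximation by conjugation, as in \cite{AK,FH}, to a fixed vector field $X$ which is far from the circle action. We single out two kinds of families of invariant tori with Liouville frequencies. Within such a family, a $C^\infty$-small perturbation conjugate to $X$ can make all the tori visit a neighbourhood of any one of them. It then suffices to find an $X$ whose invariant tori are dense, include all minimal sets, and are linked to each other by families of these two kinds.

In the topological part we construct $X$. We cut the orbit space $B$ along a \emph{wall} $W$, so that the part of $M$ over $B\setminus W$ is fibred by $3$-tori. On these we place linear flows, which tend flatly to the circle action as one approaches the wall; cutting a manifold open in this way is familiar from \cite{AK,Katok}. The fibres over $W$ remain closed orbits, and we break all of them with a single plug of Wilson's type. The new feature is that the invariant $2$-tori of this plug are not isolated from the rest of the dynamics. They form families which lead out of the plug and join the $3$-tori. Along these families the perturbations can pull them out into $M$.

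Part of this construction resembles the \emph{dynamical handlebody} of Cieliebak, Gonz\'alez-Prieto and Miranda \cite{CGM}. To realize computable functions by Reeb flows, they put an entire mechanism on one thickened graph. They transplant it into a given manifold by choosing charts for the vertices and transverse arcs for the edges, and they produce prescribed disk maps by running an isotopy slowly along a long handle. Similarly, the base of our plug is a thickened tree (\S\ref{ss:handlebody}), and our perturbations are slowly executed disk maps (\S\ref{sec:disk}). No result of \cite{CGM} is needed. Apart from standard differential topology \cite{Hirsch,Milnor}, the proof is self-contained.

We stress that Gottschalk's original case $S^3$ is not settled here, and that our flows are not claimed to preserve a volume form.

\section{Minimal flows and conjugation}\label{sec:conj}

All objects are of class $C^\infty$, and spaces of vector fields carry the $C^\infty$ topology. We write $\T=\R/\Z$ and denote by $\DD^d$ the closed unit ball in $\R^d$. In this section and the next, $X$ is a nowhere vanishing vector field on a closed manifold $M$. The words \emph{orbit} and \emph{invariant} refer to $X$ unless stated otherwise.

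\subsection{Catching orbits}
A \emph{conjugate} of $X$ is a vector field $f\,h_*X$, where $h$ is a diffeomorphism and $f$ is a positive function. Its orbits are the images under $h$ of the orbits of $X$. An open set $O$ \emph{catches} a compact invariant set $K$ if it meets every orbit in $K$.

\begin{lem}\label{lem:open}
Let $Y$ be a vector field, $O$ an open set and $K$ a compact set such that the $Y$-orbit of each point of $K$ meets $O$. Then there is a neighbourhood $K'$ of $K$ such that the same holds for all points of $K'$ and all vector fields sufficiently $C^1$-close to $Y$.
\end{lem}

\begin{proof}
For each point of $K$, choose a time at which its orbit lies in $O$. This condition persists for nearby points and nearby vector fields. Now use the compactness of $K$.
\end{proof}

We will be concerned with two properties of an open set $O$. The property $\Meet(A)$ says that $O\cap A\neq\varnothing$, and $\Catch(K)$ says that $O$ catches $K$.

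\begin{defn}\label{def:leads}
Let $\cP,\cQ$ be properties of open subsets of $M$. We write $\cP\leads\cQ$ if the following holds. Whenever $O$ has property $\cP$ and catches a compact invariant set $L$ (possibly empty), every neighbourhood of $X$ contains a conjugate $f\,h_*X$ such that $h^{-1}(O)$ has property $\cQ$ and catches $L$.
\end{defn}

\begin{lem}\label{lem:formal}
\begin{enumerate}
\item[(a)] The relation $\leads$ is transitive.
\item[(b)] If $\Catch(K)\leads\Catch(K_i)$ for $i=1,2$, then $\Catch(K)\leads\Catch(K_1\cup K_2)$.
\item[(c)] If $\Meet(M)\leads\Catch(M)$, then $X$ is a limit of minimal vector fields.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\mathcal U$ be an open neighbourhood of $X$. Choose $f_1(h_1)_*X\in\mathcal U$ for the first relation. Then apply the second relation to $h_1^{-1}(O)$, obtaining $f_2(h_2)_*X$ so close to $X$ that $f_1(h_1)_*\bigl(f_2(h_2)_*X\bigr)\in\mathcal U$. This is a conjugate of $X$ by $h_1\circ h_2$.

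(b) Argue as in (a). In the first step replace $L$ by $L\cup K$, and in the second by $L\cup K_1$.

(c) Let $\mathcal X$ be the closure of the set of conjugates of $X$. It is a complete metric space. For a nonempty open set $O$, let $\mathcal X_O\subset\mathcal X$ consist of the fields all of whose orbits meet $O$. This set is open by Lemma~\ref{lem:open}. To see that it is dense, let $f_1(h_1)_*X$ be any conjugate and apply the hypothesis to $h_1^{-1}(O)$. We obtain conjugates $f_2(h_2)_*X$ arbitrarily close to $X$ all of whose orbits meet $h_1^{-1}(O)$. Then $f_1(h_1)_*\bigl(f_2(h_2)_*X\bigr)$ lies in $\mathcal X_O$ and is arbitrarily close to $f_1(h_1)_*X$. By Baire's theorem, the intersection of the $\mathcal X_O$ over a countable base of open sets is dense in $\mathcal X$. Its elements are minimal.
\end{proof}

\subsection{Admissible sequences}\label{ss:admissible}
Let $r\geq1$. A sequence of diffeomorphisms $h_j$ is \emph{$r$-admissible} if
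\begin{itemize}
\item $f_j(h_j)_*X\to X$ in $C^r$ for some positive functions $f_j$;
\item for each $j$, every orbit contains a fixed point of $h_j$.
\end{itemize}
Suppose that $O$ catches $K$, and let $K'$ be given by Lemma~\ref{lem:open} with $Y=X$. Applying that lemma to the fields $f_j(h_j)_*X$, we see that for large $j$
\begin{equation}\label{eq:catch}
h_j^{-1}(O)\ \text{ meets every orbit that meets }\ h_j^{-1}(K').
\end{equation}
By the second condition, this includes all orbits in $K$. So an admissible sequence eventually retains any compact invariant set that $O$ catches. Therefore, to prove $\cP\leads\cQ$ it is enough to find, for each $O$ with property $\cP$ and each $r$, an $r$-admissible sequence such that $h_j^{-1}(O)$ has property $\cQ$ for large $j$.

We will check the first condition in charts where $X=f_0Y$ with $f_0>0$. If $h$ has compact support in such a chart, then $f\,h_*X=f_0\,h_*Y$ for the positive function $f=f_0/(f_0\circ h^{-1})$, extended by $1$. Hence it suffices to estimate $h_*Y-Y$.

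\section{Disk maps along Liouville tori}\label{sec:disk}

\subsection{Slow angles and contractions}
We call $\om\in\R^2$ \emph{Liouville} if the ratio of its components is a Liouville number. Then there is a sequence of vectors $q\in\Z^2$ with $|q|\to\infty$ such that
\[
\eps:=q\cdot\om\neq0\qquad\text{and}\qquad \eps=O(|q|^{-N})\ \text{ for every }N.
\]
All limits in this section are taken along this sequence. For $\theta\in\T^2$ we put $\varphi=q\cdot\theta\in\T$. This angle moves with speed $\eps$ along the linear field $\om\cdot\p_\theta$. The set $\{\varphi=0\}$ meets any given nonempty open subset of $\T^2$ once $|q|$ is large.

Fix a function $\eta:\R\to[0,1]$ with support in $(-1,1)$ and $\eta(0)=1$. For $0<\delta\leq1/4$, define $\eta_\delta:\T\to[0,1]$ by $\eta_\delta(\varphi)=\eta(\varphi/\delta)$ for $|\varphi|\leq 1/2$.

Next, fix a nonincreasing function $\zeta$ which equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. For $d\geq1$, $d'\geq0$, parameters $\mu,\rho\in(0,1)$ and $s\in[0,1]$, define a map of $\R^d\times\R^{d'}$ by
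\begin{equation}\label{eq:kappa}
\kappa_s(y,y')=\Bigl(\Bigl[1-s(1-\mu)\,\zeta\Bigl(\frac{|y|-1}{\rho}\Bigr)\zeta\Bigl(\frac{|y'|}{\rho}\Bigr)\Bigr]y,\ y'\Bigr).
\end{equation}
Its radial derivative in $y$ is at least $\mu$. So it is a diffeomorphism, with Jacobian at least $\mu^d$. It is supported within distance $2\rho$ of the ball $\DD^d\times\{0\}$. We have $\kappa_0=\mathrm{Id}$, and $\kappa_1$ is multiplication by $\mu$ on this ball. Let $\xi_s=(\p_s\kappa_s)\circ\kappa_s^{-1}$ be the generating vector field. For fixed $\mu$, each derivative of $\kappa_s$, $\kappa_s^{-1}$ and $\xi_s$ in $(s,y,y')$ is bounded by a power of $1/\rho$ times a constant.

Any embedded closed $d$-ball in a manifold has a neighbourhood with coordinates in which it becomes $\DD^d\times\{0\}$. Any interior point of the ball can be taken as the origin.

\subsection{Twisted families}

\begin{defn}
A \emph{twisted family} is an open subset $\T^2\times\T\times V\subset M$, with coordinates $(\theta,\tau,x)$ and $V\subset\R^d$ open, on which
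\[
X=f_0\,\bigl(\om\cdot\p_\theta+\beta(x)\,\p_\tau\bigr).
\]
Here $f_0$ is a positive function, $\om$ is a constant Liouville vector, and $\beta$ is arbitrary. The invariant tori $T_x=\T^3\times\{x\}$ are its \emph{levels}.
\end{defn}

\begin{lem}\label{lem:twisted}
Consider a twisted family, an embedded closed $d$-ball $\Delta\subset V$, and points $x_0,x_1\in\Delta$. Then
\begin{enumerate}
\item[(a)] $\Meet(T_{x_0})\leads\Meet(T_{x_1})$;
\item[(b)] $\Catch(T_{x_0})\leads\Catch(\T^3\times\Delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), the set $O$ contains a product $O_1\times O_2\times O_3$ of nonempty open sets with $x_0\in O_3$. In case (b), let $K'$ be the neighbourhood of $T_{x_0}$ given by Lemma~\ref{lem:open}, and choose an open set $O_3\ni x_0$ with $\T^3\times O_3\subset K'$. Choose coordinates in which $\Delta=\DD^d$ and $0\in O_3$. Fix $\mu$ with $\mu\Delta\subset O_3$, and fix $\rho$ so small that the maps \eqref{eq:kappa}, with $d'=0$, have compact support in the chart.

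Given $r$, put $\delta=|q|^{-r-1}$. Fix a function $\chi$ on $\T$ with support in $(1/4,1/2)$ and integral $1$. Define
\[
G(\varphi,x)=\beta\bigl(\kappa_{\eta_\delta(\varphi)}(x)\bigr)-\beta(x),\qquad
\bar G(x)=\int_\T G(\varphi,x)\,d\varphi,
\]
\[
\Psi(\varphi,x)=\int_{-1/4}^{\varphi}\bigl(G(\varphi',x)-\chi(\varphi')\bar G(x)\bigr)\,d\varphi'.
\]
Note that $\bar G$ is $\delta$ times a fixed smooth function of $x$ with compact support. The function $\Psi$ is periodic in $\varphi$ and vanishes for $\varphi\in[1/2,3/4]$. Consider the compactly supported diffeomorphism
\[
h(\theta,\tau,x)=\Bigl(\theta,\ \tau+\eps^{-1}\Psi(\varphi,x),\ \kappa_{\eta_\delta(\varphi)}(x)\Bigr),\qquad \varphi=q\cdot\theta .
\]
Let $Y=\om\cdot\p_\theta+\beta\p_\tau$. The $\tau$-component of $dh(Y)$ is
\[
\beta(x)+\p_\varphi\Psi=\beta\bigl(\kappa_{\eta_\delta(\varphi)}(x)\bigr)-\chi(\varphi)\bar G(x).
\]
Since $h$ preserves $x$ where $\chi(\varphi)\neq0$, we obtain
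\[
h_*Y-Y=\eps\,\eta_\delta'(\varphi)\,\xi_{\eta_\delta(\varphi)}-\chi(\varphi)\bar G(x)\,\p_\tau .
\]
The $C^r$ norms of the two terms are $O(|\eps|\,\delta^{-r-1}|q|^r)$ and $O(\delta|q|^r)$. Both tend to zero. Along every orbit in the family, $\varphi$ takes all values, and $h$ is the identity where $\varphi=1/2$. Hence these diffeomorphisms form an $r$-admissible sequence.

For (a), take $|q|$ large and choose $\theta\in O_1$ with $\varphi=0$. Then $h$ maps the circle $\{\theta\}\times\T\times\{x_1\}$ onto $\{\theta\}\times\T\times\{\mu x_1\}$, which meets $O$. For (b), every orbit in $\T^3\times\Delta$ contains a point with $\varphi=0$. This point is mapped into $\T^3\times\mu\Delta\subset K'$, so \eqref{eq:catch} applies.
\end{proof}

\subsection{Flat families}

\begin{defn}
A \emph{flat family} is a subset $\T^2\times\Delta$ of an open set $\T^2\times V\subset M$, where $\Delta\subset V$ is an embedded closed ball of any positive dimension, such that on $\T^2\times V$
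\[
X=f_0\,(\om\cdot\p_\theta+Z).
\]
Here $f_0$ is a positive function and $\om$ is a constant Liouville vector. The field $Z$ is tangent to the slices $\{\theta\}\times V$ and vanishes to infinite order along $\T^2\times\Delta$.
\end{defn}

\begin{lem}\label{lem:flat}
For a flat family and any $x_0\in\Delta$, we have $\Catch(\T^2\times\{x_0\})\leads\Catch(\T^2\times\Delta)$.
\end{lem}

\begin{proof}
Let $K'$ be the neighbourhood of $\T^2\times\{x_0\}$ given by Lemma~\ref{lem:open}. Choose coordinates in which $\Delta=\DD^d\times\{0\}$, and a number $\mu$, such that $\T^2\times\mu\Delta\subset K'$. This time we use \eqref{eq:kappa} with $\rho=1/|q|$ and set
\[
h(\theta,x)=\bigl(\theta,\kappa_{\eta_{1/4}(\varphi)}(x)\bigr).
\]
Each derivative of $h$ and $h^{-1}$ grows at most polynomially in $|q|$. For $Y=\om\cdot\p_\theta+Z$ we have
\[
h_*Y-Y=\eps\,\eta_{1/4}'(\varphi)\,\xi_{\eta_{1/4}(\varphi)}+(h_*Z-Z).
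\]
The first term tends to zero in every $C^r$ norm because $\om$ is Liouville. The second is supported within distance $2\rho$ of $\T^2\times\Delta$. There the $C^r$ norm of $Z$ is $O(\rho^N)$ for every $N$, so this term tends to zero as well.

Since $Y\varphi=\eps\neq0$, an orbit which never left the support of $h$ would reach $\{\varphi=1/2\}$, where $h$ is the identity. Thus the sequence is $r$-admissible for every $r$. Finally, every orbit in $\T^2\times\Delta$ contains a point with $\varphi=0$, which $h$ maps into $K'$. We conclude by \eqref{eq:catch}.
\end{proof}

\section{Handlebodies and plugs}

From now on, $\pi:M\to B$ is a principal $\T$-bundle over a closed connected manifold of dimension $m\geq4$, and $R$ is the generator of the action. Embed $\T^2\times\R^{m-2}$ into a coordinate ball of $B$ and trivialize the bundle there. This gives coordinates $(u,\theta,x)\in\T\times\T^2\times\R^{m-2}$ on part of $M$, with $R=\p_u$. We put
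\[
Q=\Int\DD^{m-2},\qquad B_0=\T^2\times\DD^{m-2}\subset B.
\]

\subsection{Walls}
The first step is to cut $B$ open so that only a copy of $\Int B_0$ remains.

\begin{lem}\label{lem:wall}
There are a point $x^\circ\in\p\DD^{m-2}$ and finitely many compact connected hypersurfaces in $B\setminus\Int B_0$, possibly with boundary, with the following properties. We call the hypersurfaces \emph{sheets} and their union $W$ the \emph{wall}.
\begin{itemize}
\item[(i)] Any two sheets are joined by a chain of sheets in which consecutive ones have a nonempty open subset in common.
\item[(ii)] One sheet contains a neighbourhood of $\T^2\times\{x^\circ\}$ in $\p B_0$, and no sheet has a boundary point on $\T^2\times\{x^\circ\}$.
\item[(iii)] There is an equivariant diffeomorphism $\pi^{-1}(B\setminus W)\to\T\times\T^2\times Q$ which is the identity at all points $(u,\theta,x)$ with $x\in Q$ near $x^\circ$.
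\end{itemize}
\end{lem}

\begin{proof}
The manifold $B$ is obtained from $B_0$ by attaching finitely many handles of positive index \cite{Milnor}. We smooth each attachment by filling in its concave corner. This gives compact domains $B_0\subset B_1\subset\dots\subset B_k=B$ with smooth boundaries $\Sigma_i$, such that each component of $\Sigma_i$ has a nonempty open subset in common with $\Sigma_{i-1}$. Put
\[
C_0=\Int B_0,\qquad C_i=(\Int B_i)\setminus B_{i-1},\qquad a_i=\Sigma_{i-1}\cap\Int B_i\qquad(i\geq1).
\]
If the $i$-th handle has index $j$, then $C_i\cup a_i$ is diffeomorphic to $\DD^j\times\R^{m-j}$, with boundary $a_i$. The sets $C_i$ form a partition of $B\setminus\bigcup\Sigma_i$.

In each $a_i$ choose a small closed $(m-1)$-ball $\bar d_i$, and call its interior $d_i$ a \emph{door}. We require that, for each $j$, the ball $\bar d_i$ is either disjoint from $\Sigma_j$ or contained in it. This holds if it is centred away from the frontiers in $\Sigma_{i-1}$ of the closed sets $\Sigma_j\cap\Sigma_{i-1}$, which are nowhere dense. Then one side of $d_i$ lies in $C_i$, and the other lies in a single $C_j$ with $j<i$. The balls $\bar d_i$ are pairwise disjoint.

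The sheets are the components of the hypersurfaces $\Sigma_i$ with all doors removed. Since $\Sigma_0=\T^2\times S^{m-3}$ is connected, (i) holds if the doors are small. For small doors we can also choose $x^\circ$ such that $\T^2\times\{x^\circ\}$ misses all $\bar d_i$. This gives (ii).

For (iii), note that
\[
B\setminus W=C_0\cup(C_1\cup d_1)\cup\dots\cup(C_k\cup d_k).
\]
The manifold $\DD^j\times\R^{m-j}$ is diffeomorphic to $\DD^m$ with a closed subset of its boundary removed. By the disk theorem, $C_i\cup d_i$ is therefore diffeomorphic to the union of $\Int\DD^m$ and an open hemisphere, that is, to $d_i\times[0,\infty)$. Thus $C_k\cup d_k$ is an external collar attached along $d_k$ to the preceding pieces. We can absorb it into them by an isotopy of embeddings which is stationary outside $C_k$ and a small neighbourhood of $\bar d_k$. Next we absorb $C_{k-1}\cup d_{k-1}$, and so on. The result is an isotopy of embeddings from the identity of $B\setminus W$ to a diffeomorphism onto $C_0$. It is stationary on the part of $C_0$ near $\T^2\times\{x^\circ\}$. Lift it to $M$ by parallel transport.
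\end{proof}

We use (iii) to identify $\pi^{-1}(B\setminus W)$ with $\T^3\times Q$, again with coordinates $(u,\theta,x)$.

Choose coordinates $(s,t)\in\R^{m-3}\times\R$ on a small neighbourhood of $x^\circ$ in $\R^{m-2}$, defined for $|s|,|t|<2$, in which $\DD^{m-2}=\{t\geq0\}$. We take the neighbourhood so small that the assertions of (ii) and (iii) hold throughout it. Let $\gamma:\R\to[0,1)$ be a function that vanishes exactly on $(-\infty,0]$, and put
\[
\Delta=\{(s,\gamma(s_1)):|s|\leq1\},\qquad \ell=\Delta\cap Q .
\]
Thus $\Delta$ is a closed $(m-3)$-ball. One half of it lies in $\p\DD^{m-2}$, and the other half $\ell$ branches off tangentially into $Q$.

\subsection{From the wall to a handlebody}\label{ss:handlebody}
We now cover the whole wall by one family of tori, parametrized by $\Delta$.

\begin{lem}\label{lem:handlebody}
There are an open neighbourhood $V$ of $\Delta$ in $\R^{m-2}$ and an embedding $e:\T^2\times V\to M$, transverse to $R$, such that
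\begin{itemize}
\item[(a)] $e(\theta,x)=(0,\theta,x)$ for all $x$ near the closure of $\ell$;
\item[(b)] $\pi\circ e$ maps $\T^2\times(\Delta\setminus\ell)$ onto $W$.
\end{itemize}
\end{lem}

\begin{proof}
We build the image of $\T^2\times\Delta$ by attaching a thickened tree to the \emph{root} $P_0=\{0\}\times\T^2\times\Delta\subset M$.

\emph{The $0$-handles.} For small $\rho>0$, write each sheet as a finite union of smooth closed $(m-1)$-balls of diameter less than $\rho$. Add one such ball inside each of the common open sets in Lemma~\ref{lem:wall}(i). We can arrange that each ball meets at most $N$ others, with $N$ independent of $\rho$.

Fix a connection, and lift each ball to $M$ by radial parallel transport from one of its points. In local trivializations from a fixed finite atlas, the fibre coordinate oscillates by $O(\rho)$ on each lift. The same holds for the part of $P_0$ over any one ball. So for small $\rho$ we can rotate the lifts, one after the other, to make each of them disjoint from $P_0$ and from the previous ones. Denote the resulting disjoint lifts by $P_1,\dots,P_l$.

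\emph{The $1$-handles.} We claim that for every sheet $S$, the set
\[
\pi^{-1}(\Int S)\setminus F,\qquad F=\pi^{-1}(\Int S)\cap(P_0\cup\dots\cup P_l),
\]
is connected. No sheet lies in one of the small balls. No sheet lies in $\pi(P_0)$ either, since by Lemma~\ref{lem:wall}(ii) it would then be a closed hypersurface inside $\T^2\times\Delta$. Hence $F$ is a finite disjoint union of closed sets, each homeomorphic to a proper closed subset of the connected $(m-1)$-manifold $\Int S$. It follows that the compactly supported \v Cech cohomology $H_c^{m-1}(F;\Z/2)$ vanishes. By duality, $F$ does not separate the connected $m$-manifold $\pi^{-1}(\Int S)$. This proves the claim.

By Lemma~\ref{lem:wall}(i), there is a tree with vertices $P_1,\dots,P_l$ in which each edge joins two lifts lying over a common sheet. Add one edge from $P_0$ to a lift over the sheet of Lemma~\ref{lem:wall}(ii). By the claim, we can realize each edge by an arc over the interior of the corresponding sheet. The arc joins boundary points of its two vertices, continues these sections smoothly at its ends, and is otherwise disjoint from all $P_i$. We start the arc from $P_0$ at a boundary point with $s_1<0$. Since the sheets have dimension at least $3$, general position makes the arcs disjoint and their projections embedded.

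Thicken each projected arc to a thin band in its sheet. Lift the band by a section that extends the arc and matches the two vertices at its ends. After rounding corners within the sheets, the union of the $P_i$ and the lifted bands is a compact submanifold $P\subset M$. The map $\pi|_P$ is an immersion with image $W\cup(\T^2\times\ell)$.

\emph{The parametrization.} Since the graph is a tree, $P$ is the boundary connected sum of $P_0$ and a ball. So there is a diffeomorphism $e:\T^2\times\Delta\to P$ which is the standard one outside a small neighbourhood of the attaching point. It satisfies (b). The normal line bundle of the immersion $\pi\circ e$ is trivial, because it is trivial over $\T^2\times\{x\}$ for $x\in\ell$. Hence $e$ extends to an embedding of $\T^2\times V$ transverse to $R$, and we can choose the extension to satisfy (a).
\end{proof}

\subsection{From the handlebody to a flow}\label{ss:model}
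Choose $b,c>0$ such that $1,b,c$ are rationally independent and $b$, $c$, $b/c$ are Liouville numbers. Such pairs form a residual set. Put $\om=(b,c)$.

Pick two distinct points $x_\pm\in\ell$. Let $\ell_\pm$ be the segments parallel to the $t$-axis from $x_\pm$ up to points $y_\pm$ with $t=1$. Let $\ell'_\pm\subset\ell_\pm\setminus\{x_\pm\}$ be nondegenerate closed subsegments ending at $y_\pm$. The set
\[
Q'=Q\setminus(\ell\cup\ell_+\cup\ell_-)
\]
is open, dense and connected. Let $Q_\pm$ be small open neighbourhoods of $\ell_\pm$ with disjoint compact closures in $Q$. We construct $X$ in three steps.

\smallskip
{\bf The background flow.}
Let $\Gamma:[0,1]\to\R^2$ be a smooth path that runs along straight segments from $\Gamma(0)=(b,c)$ to $\Gamma(1/2)=(b,-c)$ and on to $\Gamma(1)=(-b,-c)$. We take it to be constant near the parameters $0$, $1/2$ and $1$. Choose a compactly supported function $\sigma:Q\to[0,1]$ which equals $0$ on $Q_+$ and $1$ on $Q_-$.

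Choose a function $\lambda:Q\to(0,\infty)$ which equals $1$ near $\overline{Q}_+\cup\operatorname{supp}\sigma$, and such that $\lambda\,\om\cdot\p_\theta$ extends by zero to a smooth vector field on $M$. For instance, take $\lambda=\sum\lambda_j\chi_j$, where $(\chi_j)$ is a locally finite partition of unity on $Q$ with compact supports, and the constants $\lambda_j>0$ equal $1$ at first and then decrease sufficiently fast. Put $g=\lambda\cdot(\Gamma\circ\sigma)$ and
\[
X_0=\p_u+g(x)\cdot\p_\theta\ \text{ on }\T^3\times Q,\qquad X_0=R\ \text{ on }\pi^{-1}(W).
\]
This is a smooth vector field on $M$, and $g=\pm\om$ on $Q_\pm$.

\smallskip
{\bf The plug.}
By Lemma~\ref{lem:handlebody}, the field $X_0$ is transverse to the hypersurface $e(\T^2\times V)$ at all points of $e(\T^2\times\Delta)$. Indeed, over $W$ it equals $R$, and over $\T^2\times\ell$ it is transverse to $\{u=0\}$. Shrink $V$ and choose $0<\delta<1/8$ such that the flow of $X_0$ yields an embedded flow box
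\[
E:\T^2\times V\times[-2\delta,2\delta]\to M,\qquad E(\theta,x,0)=e(\theta,x),\qquad E_*\p_z=X_0 .
\]
We take $V$ so thin that its closure misses $\ell'_\pm$, and that $E(\theta,x,z)$ lies in $\T^3\times Q_\pm$ only for $x\in Q_\pm$, in which case
\[
E(\theta,x,z)=(z,\ \theta\pm z\om,\ x).
\]
Thus on $\T^3\times Q_\pm$ we have $z=u$, and the fields $\p_\theta$ of the two coordinate systems agree.

Choose functions $v_0,w_0$ of $(x,z)\in V\times(-2\delta,2\delta)$ such that
\begin{itemize}
\item[(P1)] $0\leq v_0\leq1$, and $1-v_0$ and $w_0$ have compact support;
\item[(P2)] $v_0$ is even in $z$, $w_0$ is odd in $z$, and $zw_0\geq0$;
\item[(P3)] $v_0$ vanishes exactly on $\Delta\times\{-\delta,\delta\}$, it does so to infinite order, and $w_0\neq0$ on this set.
\end{itemize}
Outside the flow box we put $v_0=1$ and $w_0=0$. The field $v_0X_0+w_0\,\om\cdot\p_\theta$ is obtained from $X_0$ by inserting a mirror-symmetric plug as in \cite{Wilson}. It contains two families of invariant tori, at $z=\delta$ and $z=-\delta$, which rotate in opposite directions.

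\smallskip
{\bf The exits.}
Finally, we lead each of the two families out of the plug. On $\T^3\times Q_\pm$ the functions $v_0,w_0$ depend only on $(u,x)$. The set
\[
N_\pm=(\{\pm\delta\}\times\ell_\pm)\cup(\T\times\ell'_\pm)\subset\T\times Q_\pm
\]
is disjoint from the closure of $\{\pm w_0<0\}$. So we can choose functions $v_\pm,w_\pm$ of $(u,x)\in\T\times Q_\pm$ such that
\begin{itemize}
\item[(E1)] $0\leq v_\pm\leq1$ and $w_\pm\geq0$, and the functions $1-v_\pm$ and $w_\pm$ have compact support and vanish wherever $\pm w_0<0$;
\item[(E2)] $v_\pm$ vanishes exactly on $N_\pm$, it does so to infinite order, and $w_\pm>0$ on this set;
\item[(E3)] $v_\pm$ and $w_\pm$ are independent of $u$ for $x$ near $y_\pm$.
\end{itemize}
Put $v=v_0v_\pm$ and $w=w_0\pm w_\pm$ on $\T^3\times Q_\pm$, and $v=v_0$, $w=w_0$ elsewhere. Our vector field is
\begin{equation}\label{eq:X}
X=v\,X_0+w\,\om\cdot\p_\theta .
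\end{equation}
On the invariant set $\T^3\times Q_\pm$ it reads
\begin{equation}\label{eq:exit}
X=v\,\p_u+(w\pm v)\,\om\cdot\p_\theta .
\end{equation}
Let $\Lambda=\{v=0\}\subset M$. By (P2), (P3), (E1) and (E2), the function $v$ vanishes to infinite order on $\Lambda$, and $w$ has no zero there. Hence $X$ vanishes nowhere, and $\Lambda$ is a compact union of invariant $2$-tori.

\subsection{The dynamics of $X$}

\begin{lem}\label{lem:dynamics}
There is an embedding $\Phi:\T^3\times Q'\to M$ with the following properties, where $T_x=\Phi(\T^3\times\{x\})$.
\begin{enumerate}
\item[(a)] The image $U$ of $\Phi$ is open, dense and invariant. Near each point of $Q'$, the tori $T_x$ are the levels of a twisted family.
\item[(b)] For some $x_*\in Q'$, every orbit in $T_{x_*}$ is dense in $T_{x_*}$.
\item[(c)] $T_x=\T^3\times\{x\}$ for $x\in Q'\cap Q_\pm$.
\item[(d)] The closure of every orbit outside $U$ meets $\Lambda$.
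\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi=E(\T^2\times\Delta\times[-2\delta,2\delta])$. It is contained in the closed, nowhere dense, $X_0$-invariant set $A=M\setminus(\T^3\times Q')$. Define a diffeomorphism $\Phi_1$ of $M\setminus\Pi$ in the coordinates of the flow box by
\[
\Phi_1(\theta,x,z)=\Bigl(\theta+\om\int_{-2\delta}^z\frac{w_0}{v_0}(x,z')\,dz',\ x,\ z\Bigr),\qquad x\notin\Delta .
\]
By (P1) and (P2), this is the identity near the boundary of the flow box, and we extend it by the identity. It satisfies
\[
(\Phi_1)_*X_0=X_0+\frac{w_0}{v_0}\,\om\cdot\p_\theta ,
\]
and on $\T^3\times Q_\pm$ it preserves $u$ and $x$. Consequently, on $\T^3\times Q'$ we have
\[
\Phi_1^*(X/v)=\p_u+f(u,x)\cdot\p_\theta,\qquad
f=\begin{cases}\bigl(\pm1+\frac wv-\frac{w_0}{v_0}\bigr)\,\om & \text{if }x\in Q_\pm,\\[2pt] g(x)&\text{otherwise.}\end{cases}
\]
Let $\bar f(x)$ be the mean of $f$ over $u\in\T$, and put
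\[
\Phi_2(u,\theta,x)=\Bigl(u,\ \theta+\int_0^u\bigl(f(u',x)-\bar f(x)\bigr)\,du',\ x\Bigr),\qquad \Phi=\Phi_1\circ\Phi_2 .
\]
Then $\Phi^*X$ is a positive multiple of $\p_u+\bar f(x)\cdot\p_\theta$, and (c) holds. The image $U=\Phi_1(M\setminus A)$ is open and dense. It is invariant, being a union of the invariant tori $T_x$.

By (E1) we have $\pm w/v\geq\pm w_0/v_0$. Hence on $Q'\cap Q_\pm$ the vector $\bar f$ is a positive multiple of $\pm\om$. Where $x$ lies outside the projections of the supports in (E1), we have $\bar f=g$. By the choice of $\Gamma$ and $\lambda$, near any point of $Q'$ the frequency vector $(1,\bar f)$ therefore has one of the forms
\[
\bigl(1,\ \pm\nu(x)b,\ \pm\nu(x)c\bigr)\ \text{ with }\nu>0,\qquad \bigl(1,\ b,\ \beta(x)\bigr),\qquad \bigl(1,\ \beta(x),\ -c\bigr).
\]
In each case two of the three components have a constant Liouville ratio. Taking the corresponding two angles as the $\T^2$-factor, we obtain a twisted family. This proves (a). At points of $Q'\cap Q_+$ near the frontier of $Q_+$ the frequency vector is $(1,b,c)$, which proves (b).

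For (d), consider first an orbit in $\T^3\times Q_\pm$ outside $U$. Along it, $x$ is a constant in $\ell\cup\ell_\pm$, and $\dot u=v(u,x)\geq0$. The function $v(\cdot,x)$ has a zero, so $u$ converges to a zero and the orbit accumulates on $\Lambda$.

Now consider an orbit outside both $U$ and $\T^3\times Q_\pm$. We claim that it meets $\Pi$. If one of its points $p$ is not in $\Pi$, then $\Phi_1^{-1}(p)$ lies in $\pi^{-1}(W)$ or in $\T^3\times\ell$. By Lemma~\ref{lem:handlebody}, every $X_0$-orbit in these two sets crosses $e(\T^2\times\Delta)$ in forward time. Follow the $X_0$-orbit of $\Phi_1^{-1}(p)$ until it first reaches $\Pi$. This happens on the face $z=-2\delta$, near which $\Phi_1$ is the identity and $X=X_0$. Hence the orbit of $p$ reaches $\Pi$ too, which proves the claim. Inside $\Pi$ the coordinate $x\in\Delta$ is constant and $\dot z=v_0$. So in at least one time direction $z$ converges to $\delta$ or $-\delta$, and the orbit accumulates on $\Lambda$.
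\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
A free circle action makes $M$ a principal bundle as above. By Lemma~\ref{lem:formal}(c), it suffices to prove $\Meet(M)\leads\Catch(M)$ for the vector field \eqref{eq:X}. Call a closed $(m-2)$-ball in $Q'$ \emph{small} if the tori $T_x$ over a neighbourhood of it are the levels of a twisted family. By Lemma~\ref{lem:dynamics}(a), the interiors of small balls cover $Q'$. Since $Q'$ is connected, any two of its points are joined by a finite chain of small balls. We use Lemma~\ref{lem:formal}(a) and (b) without further mention.

\smallskip
\emph{Step 1: $\Meet(M)\leads\Catch(T_{x_*})$.}
A nonempty open set meets the dense set $U$, and hence some $T_x$. Lemma~\ref{lem:twisted}(a), applied along a chain of small balls, gives $\Meet(T_x)\leads\Meet(T_{x_*})$. By Lemma~\ref{lem:dynamics}(b), an open set that meets $T_{x_*}$ catches it.

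\smallskip
\emph{Step 2: $\Catch(T_{x_*})\leads\Catch(\Phi(\T^3\times D))$ for every finite union $D$ of small balls.}
This follows from Lemma~\ref{lem:twisted}(b), applied along chains of small balls.

\smallskip
\emph{Step 3: $\Catch(T_{x_*})\leads\Catch(T_{x_*}\cup\Lambda)$.}
For $x$ near $y_\pm$ we have $v_0=1$ and $w_0=0$. By (E2) and (E3), the coefficients in \eqref{eq:exit} then depend only on $x$, and $w\pm v\neq0$. So the tori $\T^3\times\{x\}$ with $x$ near $y_\pm$ are the levels of a twisted family. By Lemma~\ref{lem:dynamics}(c), some of them are tori $T_x$ with $x\in Q'$. Step 2 and Lemma~\ref{lem:twisted}(b) now give
\[
\Catch(T_{x_*})\leads\Catch(\T^3\times\{y_\pm\}).
\]
In particular, we can catch the $2$-torus given by $(u,x)=(\pm\delta,y_\pm)$.

The set $\Lambda$ is a finite union of flat families. They are parametrized by
\begin{itemize}
\item the arcs $\{\pm\delta\}\times\ell_\pm$;
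\item two closed disks covering each annulus $\T\times\ell'_\pm$;
\item the balls $\Delta\times\{\pm\delta\}$ in the flow box.
\end{itemize}
For the first two kinds this follows from \eqref{eq:exit}. For the third it follows from \eqref{eq:X}, since $X_0=\p_z$ in the flow box. In each case we use that $w$ has no zero on $\Lambda$ and that $v$ vanishes there to infinite order. For each sign, the arc contains the point $(u,x)=(\pm\delta,y_\pm)$, and we may choose both disks to contain it too. The other end $(\pm\delta,x_\pm)$ of the arc corresponds to a point of $\Delta\times\{\pm\delta\}$. Hence Lemma~\ref{lem:flat}, applied to these families in turn, completes the step.

\smallskip
\emph{Step 4: $\Catch(T_{x_*}\cup\Lambda)\leads\Catch(M)$.}
Suppose that $O$ catches $T_{x_*}\cup\Lambda$, and let $K$ be the set of points whose orbits miss $O$. It is compact, invariant and disjoint from $\Lambda$. By Lemma~\ref{lem:dynamics}(d), it is contained in $U$. Choose a finite union $D$ of small balls with $K\subset\Phi(\T^3\times\Int D)$. The set
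\[
L=M\setminus\Phi(\T^3\times\Int D)
\]
is compact and invariant, and $O$ catches it. Apply Step 2 with this $L$ in Definition~\ref{def:leads}. We obtain conjugates $f\,h_*X$ arbitrarily close to $X$ for which $h^{-1}(O)$ catches both $L$ and $\Phi(\T^3\times D)$. The union of these two sets is $M$.

\smallskip
Steps 1, 3 and 4 together give $\Meet(M)\leads\Catch(M)$. The assertion about spheres follows by taking the Hopf action. \qed

\subsection{Spheres and products}
We end with two consequences of Theorem~\ref{thm:main}.

\begin{cor}
Let $n\geq1$ and $n\neq3$. Then the following are equivalent: $S^n$ carries a continuous minimal flow; $S^n$ carries a smooth minimal flow; $n$ is odd.
\end{cor}

\begin{proof}
If $n$ is even, every continuous flow on $S^n$ has a fixed point because the Euler characteristic is nonzero. For $n=1$ take the rotation flow, and for odd $n\geq5$ apply Theorem~\ref{thm:main}.
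\end{proof}

\begin{cor}
For every closed connected manifold $B$ of dimension at least $4$, the product $S^1\times B$ carries a smooth minimal flow. \qed
\end{cor}

Note that $B$ itself need not admit a minimal homeomorphism. For instance, the square of any homeomorphism of $S^4$ has a fixed point. So the minimal flows on $S^1\times S^4$ are not suspensions over $S^4$.

\begin{rem}
The bound on the dimension is essential for our argument. The sheets have dimension $\dim M-2$, and they must contain a family of $2$-tori with at least one parameter. It is along this parameter that the tori leave the plug. In particular, the method gives no information about $S^3$. It also leaves open whether every closed connected manifold of dimension at least five with vanishing Euler characteristic carries a minimal flow.
\end{rem}

\end{document}
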